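\documentclass[a4paper,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{a4}

\title{\textsc{Fixed point property of $\mathrm{Aut}(F_n)$ with respect to Banach spaces of nontrivial type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\maketitle

\begin{abstract}
Let $B$ be a Banach space of nontrivial type. We prove that, for $n$ large enough, every affine isometric action of $\Aut(F_n)$ on $B$ has a fixed point. The assumption on $B$ is optimal. It covers all superreflexive spaces, and in particular the non-commutative $L_p$-spaces for $1<p<\infty$.
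\end{abstract}

\section{\textsc{Introduction}}

A countable group has Kazhdan's property $(T)$ exactly when all its affine isometric actions on Hilbert spaces have fixed points. Bader, Furman, Gelander and Monod \cite{BFGM} proposed two versions of this property for Banach spaces.

\begin{df}
Let $B$ be a Banach space. A discrete group $\Gamma$ has property $(F_B)$ if each action of $\Gamma$ on $B$ by affine isometries fixes a point. It has property $(T_B)$ if, for each linear isometric representation of $\Gamma$ on $B$, there are no almost invariant vectors in $B/B^{\Gamma}$.
\end{df}

Property $(F_B)$ implies $(T_B)$ \cite[Theorem 1.3]{BFGM}, and it is much harder to obtain. Every Kazhdan group has $(T_{L^p})$ for $1<p<\infty$ \cite{BFGM}, and Olivier \cite{Ol} proved the same for the non-commutative spaces $L_p(\cM)$. On the other hand, $(T)$ gives $(F_{L^p})$ only for $1<p<2+\epsilon$, and infinite hyperbolic groups fail $(F_{L^p})$ for large $p$ \cite{Yu}. We will work in the following class of spaces.

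\begin{df}
Let $1<r\leq2$ and $\tau\geq1$. We denote by $\cT(r,\tau)$ the class of Banach spaces in which
$$\mathbb{E}\,\Big\|\sum_{j=1}^m\varepsilon_jv_j\Big\|^r\leq\tau^r\sum_{j=1}^m\|v_j\|^r$$
for all vectors $v_1,\dots,v_m$, the $\varepsilon_j$ being independent uniform signs. A Banach space has \emph{nontrivial type} if it belongs to one of these classes.
\end{df}

Superreflexive spaces have nontrivial type, and so do some non-reflexive spaces \cite{Ja}.

Higher rank lattices are by now well understood. They have $(F_{L^p})$ \cite{BFGM} and $(F_{L_p(\cM)})$ \cite{Ol}. They have $(F_B)$ for all superreflexive $B$, by the work of Lafforgue \cite{La}, Liao \cite{Li}, Oppenheim \cite{Op1}, and de Laat and de la Salle \cite{dLdlS}. Spaces of nontrivial type are treated in \cite{La,Li,dlS} over non-archimedean fields, and by Yao \cite{Yao} for $\mathrm{SL}_3(\mathbb{R})$. Banach fixed point properties are also known for universal lattices and for random groups, see for instance \cite{Mi,Op2}.

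Much less is known about the automorphism group of the free group $F_n$. Its property $(T)$ was a long-standing problem. It was settled by Kaluba, Nowak and Ozawa for $n=5$ \cite{KNO}, by Kaluba, Kielak and Nowak for $n\geq6$ \cite{KKN}, and by Nitsche for $n=4$ \cite{Ni}. These proofs rest on positivity certificates found by computer, and they use the inner product in an essential way. To our knowledge, for large $p$, no group $\Aut(F_n)$ with $n\geq2$ was known to have $(F_{\ell^p})$.

Let $x_1,\dots,x_n$ be a basis of $F_n$. Let $\Sigma_n$ be the generating set of $\Aut(F_n)$ which consists of the Nielsen automorphisms $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$ ($i\neq j$), and of the inversions $x_i\mapsto x_i^{-1}$. The main theorem is the following.

\begin{thm}\label{main}
Let $1<r\leq2$ and $\tau\geq1$. There exist $n_0$ and $C$ such that $\Aut(F_n)$ has property $(F_B)$ for all $n\geq n_0$ and all $B\in\cT(r,\tau)$. More precisely, for every affine isometric action of $\Aut(F_n)$ on $B$ and every $v\in B$, there is a fixed point whose distance to $v$ is at most
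$$Cn\max_{s\in\Sigma_n}\|s\cdot v-v\|.$$
\end{thm}

This fixed point property characterizes nontrivial type.

\begin{thm}\label{char}
For a Banach space $B$, the following are equivalent:
\begin{enumerate}
\item[(i)] $B$ has nontrivial type;
\item[(ii)] for all large $n$, every finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ has $(F_{B'})$ for every Banach space $B'$ finitely representable in $B$;
\item[(iii)] for some $n\geq2$, the group $\Aut(F_n)$ has $(F_{B'})$ for every Banach space $B'$ finitely representable in $B$.
\end{enumerate}
\end{thm}

We also obtain the counterpart for $\Aut(F_n)$ of Olivier's theorem on higher rank lattices.

\begin{thm}\label{nc}
For $1<p<\infty$, there exists $n(p)$ such that, for $n\geq n(p)$, every finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ has property $(F_{L_p(\cM)})$ for all von Neumann algebras $\cM$.
\end{thm}

Our proof gives no explicit value of $n_0$, and we do not know whether one $n$ works for all spaces of nontrivial type. We do get a single group by passing to a quotient. The next statement was proved for $L^p$-spaces by Minasyan and Osin \cite{MO}.

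\begin{cor}\label{acyl}
There is a finitely generated acylindrically hyperbolic group which has $(F_B)$ for every Banach space $B$ of nontrivial type.
\end{cor}

To prove Theorem \ref{main}, we show that a Laplacian acting on cocycles is invertible. Otherwise, letting $n\to\infty$, we find a non-zero cocycle of $\bigcup_n\Aut(F_n)$ whose values involve only finitely many basis elements each. Nontrivial type allows us to average over the remaining ones. The Nielsen relations then turn into exact identities between the averaging operators, and these identities force the cocycle to vanish.

Several ideas come from earlier work. Separating the generators which are disjoint from a given one from those which meet it is the starting point of \cite{KKN}. Fournier-Facio, Sauer and Schesler \cite{FSS} prove property $(T)$ for Brin--Thompson groups by taking a limit of energy minimizing actions on Hilbert spaces, made symmetric under a group of automorphisms, and we borrow this general scheme. Sending indices to infinity is a classical device for unitary representations of infinite symmetric groups, developed by Olshanski; see Neretin \cite{Ne} for automorphisms of free groups. The new steps are Propositions \ref{inv}, \ref{indep}, \ref{four}, \ref{cocycle} and \ref{gap}. They use neither positivity, nor strict convexity, nor reflexivity.

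Section 2 constructs the averaging operators, and Section 3 applies them to representations and cocycles. Theorem \ref{main} is proved in Section 4. Section 5 contains the proofs of the other statements, and applications to Schatten perturbations and to product replacement graphs.

\section{\textsc{Some properties of the averaging operators}}

All Banach spaces are regarded as real spaces, and all representations are linear and isometric. We write $gv$ for the image of a vector $v$ under a representation, and keep $g\cdot v$ for affine actions. We use two classical facts (see \cite[Chapter 13]{DJT}): a Banach space has nontrivial type if and only if $\ell^1$ is not finitely representable in it, and in that case its dual has nontrivial type too.

Let $\N=\{1,2,\dots\}$ and $[n]=\{1,\dots,n\}$, and consider the free group with basis $(x_a)_{a\in\N}$. The elements $x_a$ and $x_a^{-1}$ are the \emph{letters of index $a$}. For letters $y,z$ of distinct indices, the Nielsen automorphism $E(y,z)$ sends $y$ to $yz$ and fixes the letters other than $y^{\pm1}$. Its \emph{indices} are those of $y$ and $z$, and its inverse is $E(y,z^{-1})$. Automorphisms are composed as maps. Note that $E(y,z)$ and $E(y',z')$ commute if $y\neq y'$ and neither $z$ nor $z'$ has the index of $y$ or of $y'$.

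For $I\subset\N$, let $W_I$ be the group of \emph{signed permutations} of $I$. These are the automorphisms which permute the letters and move only finitely many of them, all with index in $I$. They also act on the indices, and
$$\sigma E(y,z)\sigma^{-1}=E(\sigma(y),\sigma(z)).$$
Let $G_I$ be the group generated by $W_I$ and by the Nielsen automorphisms with both indices in $I$. All these Nielsen automorphisms are conjugate under $W_I$. The groups $G_I$ and $G_J$ commute when $I\cap J=\emptyset$, and $G_{[n]}=\Aut(F_n)$ by Nielsen's theorem. We put $G=G_\N$, $W=W_\N$ and $I^c=\N\setminus I$. A direct computation gives
\begin{equation}\label{swap}
E(x_1,x_2)\,E(x_2,x_1^{-1})\,E(x_1^{-1},x_2^{-1}):\quad x_1\mapsto x_2,\quad x_2\mapsto x_1^{-1}.
\end{equation}

In the rest of the paper, $I$, $J$ and $K$ denote finite sets. A family $(\sigma_j)$ in $W_{I^c}$ is said to \emph{spread $J$ over $I$} if the sets $\sigma_j(J\setminus I)$ are pairwise disjoint. Let $B\in\cT(r,\tau)$, and put $\epsilon_m=2\tau m^{1/r-1}$.

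\begin{lem}\label{flip}
Let $\Omega$ be $\N$ or $[n]$, and let $I,J\subset\Omega$. Consider a representation of $W_\Omega$ on $B$, and a vector $v$ fixed by $W_{\Omega\setminus J}$. If the family $\sigma_1,\dots,\sigma_m,\sigma'_1,\dots,\sigma'_m$ in $W_{\Omega\setminus I}$ spreads $J$ over $I$, then
$$\Big\|\frac1m\sum_{j=1}^m\sigma_jv-\frac1m\sum_{j=1}^m\sigma'_jv\Big\|\leq\epsilon_m\|v\|.$$
\end{lem}

\begin{proof}
The vector $\sigma v$ depends only on the restriction of $\sigma$ to the letters with index in $J$. Let $\theta_j$ be the signed permutation equal to $\sigma'_j\sigma_j^{-1}$ on the letters with index in $\sigma_j(J\setminus I)$, to $\sigma_j\sigma_j'^{-1}$ on those with index in $\sigma'_j(J\setminus I)$, and to the identity elsewhere. Put $d_j=\sigma_jv-\sigma'_jv$. Then $\theta_jd_j=-d_j$, and $\theta_jd_l=d_l$ for $l\neq j$. So the norm of $\sum_j\varepsilon_jd_j$ does not depend on the signs $\varepsilon_j$. By the type inequality, it is at most $2\tau m^{1/r}\|v\|$.
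\end{proof}

Fix now a representation of $G$ on $B$. Let $V_J$ be the space of vectors fixed by $W_{J^c}$, and let $V=\bigcup_JV_J$. We have $\sigma V_J=V_{\sigma(J)}$ for $\sigma\in W$, and $G_J$ preserves $V_J$. In particular $V$ is a $G$-invariant subspace.

\begin{prp}\label{avg}
Let $v\in V_J$, and let $(\sigma_j)_{j\geq1}$ spread $J$ over $I$. The limit
$$P_Iv=\lim_{m\to\infty}\frac1m\sum_{j=1}^m\sigma_jv$$
exists in norm and depends only on $I$ and $v$. The map $P_I:V\to V$ is a linear contraction, and:
\begin{enumerate}
\item[(a)] $P_I$ is the identity on $V_I$, and $P_Iv=P_{I\cap J}v\in V_{I\cap J}$ for $v\in V_J$;
\item[(b)] $\sigma P_I=P_{\sigma(I)}\sigma$ for $\sigma\in W$, and $P_I\sigma=P_I$ for $\sigma\in W_{I^c}$;
\item[(c)] $P_IP_K=P_I$ if $I\subset K$;
\item[(d)] $P_I$ commutes with $G_I$.
\end{enumerate}
\end{prp}

\begin{proof}
Given two spreading families of size $m$, there is a third one whose sets $\sigma_j(J\setminus I)$ avoid those of the first two. By Lemma \ref{flip}, the first two means differ by at most $2\epsilon_m\|v\|$. The same bound holds for any two finite spreading families of size at least $m$, since their means are averages of means over subfamilies of size $m$. Hence the limit exists and does not depend on the family. It does not change when $J$ is enlarged, so $P_I$ is well defined, linear and contractive.

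Each element of $W_{(I\cap J)^c}$ fixes $\sigma_jv$ for all but finitely many $j$, and therefore fixes $P_Iv$. A family which spreads $J$ over $I$ also spreads $J$ over $I\cap J$. This proves (a). For (b), use the families $(\sigma\sigma_j\sigma^{-1})$ and $(\sigma_j\sigma^{-1})$ respectively to average the vector $\sigma v$. Property (c) follows from (b), since $W_{K^c}\subset W_{I^c}$. Property (d) holds because $G_I$ commutes with $W_{I^c}$.
\end{proof}

In a strictly convex space, a vector which is fixed by an average of isometries is fixed by each of them. The next proposition replaces this fact.

\begin{prp}\label{inv}
Let $v\in V_I$, and let $e\in G_{I^c}$ be a Nielsen automorphism. If $P_Iev=v$, then $v$ is fixed by $G_{I^c}$.
\end{prp}

\begin{proof}
It suffices to prove that $\delta=\|ev-v\|$ is zero. Choose Nielsen automorphisms $h_1,\dots,h_m\in G_{I^c}$ whose sets of indices $J_1,\dots,J_m$ are pairwise disjoint. They are conjugate to $e$ under $W_{I^c}$, so $P_Ih_jv=v$ and $\|h_jv-v\|=\delta$. For $A\subset[m]$, put $h_A=\prod_{j\in A}h_j$.

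Let $l\in A$ and $K=I\cup\bigcup_{j\neq l}J_j$. By Proposition \ref{avg} (d) and (a),
$$P_Kh_Av=h_{A\setminus\{l\}}P_Kh_lv=h_{A\setminus\{l\}}P_Ih_lv=h_{A\setminus\{l\}}v.$$
Fix $j$, and use (c) to remove the elements $l\neq j$ of $A$ one after the other. We find that $P_{I\cup J_j}h_Av$ is equal to $h_jv$ if $j\in A$, and to $v$ otherwise.

Choose $\psi_j\in B^*$ of norm at most $1$ with $\psi_j(h_jv-v)=\delta$. Extend $\psi_j\circ P_{I\cup J_j}$ to a functional $\varphi_j\in B^*$ of norm at most $1$. Given signs $\varepsilon_j$, let $A=\{j\mid\varepsilon_j=1\}$. Then
$$m\delta=\sum_{j=1}^m\varepsilon_j\varphi_j\big(h_Av-h_{[m]\setminus A}v\big)\leq2\|v\|\,\Big\|\sum_{j=1}^m\varepsilon_j\varphi_j\Big\|.$$
Since $B^*$ has nontrivial type, the mean of the right-hand side over the signs is $o(m)$. Hence $\delta=0$.
\end{proof}

Finally, we compare $P_I$ with averages over finite groups. Let $n_k\to\infty$, and let $\Aut(F_{n_k})$ be represented on $X_k\in\cT(r,\tau)$. Let $B$ be the ultraproduct of the $X_k$ along a free ultrafilter. Then $B\in\cT(r,\tau)$, and $G$ is represented on $B$, since each $g\in G$ lies in $\Aut(F_{n_k})$ for large $k$. Denote by $P_I^k$ the operator on $X_k$ which averages over $W_{[n_k]\setminus I}$.

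\begin{prp}\label{ultra}
Let $(v_k)$ be a bounded sequence, with $v_k\in X_k$ fixed by $W_{[n_k]\setminus J}$. Then its class $v$ belongs to $V_J$, and the class of $(P_I^kv_k)$ is $P_Iv$.
\end{prp}

\begin{proof}
The first assertion is clear. Let $(\sigma_j)$ spread $J$ over $I$, and fix $m$. For large $k$, put $w_k=\frac1m\sum_{j\leq m}\sigma_jv_k$, so that $P_I^kw_k=P_I^kv_k$. Let $K=\bigcup_{j\leq m}\sigma_j(J\setminus I)$. The proportion of elements $\sigma\in W_{[n_k]\setminus I}$ with $\sigma(K)\cap K=\emptyset$ tends to $1$. For such $\sigma$, Lemma \ref{flip} gives $\|\sigma w_k-w_k\|\leq\epsilon_m\|v_k\|$. Therefore
$$\limsup_k\|P_I^kv_k-w_k\|\leq\epsilon_m\sup_k\|v_k\|.$$
It remains to let $m\to\infty$.
\end{proof}

\section{\textsc{Tame vectors and tame cocycles}}

In this section, $G$ is represented on a Banach space $B$ of nontrivial type. Let $B_J\subset V_J$ be the space of vectors fixed by $G_{J^c}$. It is preserved by $G_J$, and $\sigma B_J=B_{\sigma(J)}$ for $\sigma\in W$. The vectors of $\bigcup_JB_J$ are called \emph{tame}; they form a $G$-invariant subspace. We write $P_1$, $P_{12}$, $B_{12}$ for $P_{\{1\}}$, $P_{\{1,2\}}$, $B_{\{1,2\}}$, and so on. Proposition \ref{avg} will be used without further reference.

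\begin{lem}\label{absorb}
Let $v\in B_J$. Then $P_Iv\in B_{I\cap J}$, and $P_Igv=P_Iv$ for all $g\in G_{I^c}$.
\end{lem}

\begin{proof}
Let $(\sigma_j)$ spread $J$ over $I$. Since $\sigma_jv\in B_{\sigma_j(J)}$, each element of $G_{(I\cap J)^c}$ fixes $\sigma_jv$ for all but finitely many $j$. This proves the first assertion.

For the second one, enlarge $J$ so that $g\in G_{J\setminus I}$, and choose $(\sigma_j)$ accordingly. The elements $g_j=\sigma_jg\sigma_j^{-1}$ commute, and $g_j$ fixes $\sigma_lv$ for $l\neq j$. Hence
\begin{equation}\label{parallel}
\frac1m\sum_{j=1}^m\sigma_jgv=g_1\cdots g_m\Big(\frac1m\sum_{j=1}^m\sigma_jv\Big).
\end{equation}
The vector in brackets tends to $P_Iv$, which is fixed by the isometries $g_1\cdots g_m$. So the left-hand side tends to $P_Iv$ too.
\end{proof}

The next identity is the main tool. Here the automorphism involves an index over which we do not average.

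\begin{prp}\label{indep}
Let $h$ be a Nielsen automorphism whose set of indices $\{a,a'\}$ is disjoint from $I$. Then
$$P_{I\cup\{a'\}}hv=P_Iv\qquad\textrm{for all }v\in B_{I\cup\{a\}}.$$
\end{prp}

\begin{proof}
Write $h=E(y,z)$. Suppose first that $y$ has index $a$. Choose signed permutations $\sigma_j\in W_{(I\cup\{a'\})^c}$ such that the indices $a_j=\sigma_j(a)$ are distinct. The elements $g_j=\sigma_jh\sigma_j^{-1}=E(\sigma_j(y),z)$ commute and belong to $G_{I^c}$. For $l\neq j$, the element $g_j$ fixes $\sigma_lv\in B_{I\cup\{a_l\}}$. Thus (\ref{parallel}) holds with $h$ in place of $g$. Its left-hand side tends to $P_{I\cup\{a'\}}hv$, and its right-hand side tends to $P_Iv$ as before.

Suppose now that $y$ has index $a'$. The conjugates of $h$ no longer commute, and we argue by duality. Let $Y$ be the closure of the space of tame vectors. Its dual $Y^*$ has nontrivial type and carries the contragredient representation. Denote by $P'_K$ the averaging operators of this representation.

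Let $\varphi\in Y^*$. By Lemma \ref{absorb}, the functional $\varphi\circ P_{I\cup\{a'\}}$, defined on tame vectors, extends to an element $\psi\in Y^*$ which is fixed by $G_{(I\cup\{a'\})^c}$. The first case applies to $\psi$ and $h^{-1}=E(y,z^{-1})$, with $a$ and $a'$ exchanged. It gives
$$P'_{I\cup\{a\}}h^{-1}\psi=P'_I\psi=P'_{I\cup\{a\}}\psi.$$
Since $v$ is fixed by $W_{(I\cup\{a\})^c}$, applying $P'_{I\cup\{a\}}$ to a functional does not change its value at $v$. So $\psi(hv)=\psi(v)$. As $\varphi$ is arbitrary, we get $P_{I\cup\{a'\}}hv=P_{I\cup\{a'\}}v=P_Iv$.
\end{proof}

Each Nielsen automorphism which has $1$ as an index is conjugate under $W_{\{1\}^c}$ to exactly one of
$$e_1=E(x_1,x_2),\quad e_2=E(x_1^{-1},x_2),\quad e_3=E(x_2,x_1),\quad e_4=E(x_2,x_1^{-1}).$$
Let $e'_i$ be obtained from $e_i$ by replacing $x_2$ with $x_3$. We need two sets of relations, which are checked by evaluating both sides on $x_1,x_2,x_3$. The first one is
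\begin{equation}\label{triangle}
e_ie'_ih_i=h_ie'_i,\qquad h_1=h_2=E(x_3^{-1},x_2^{-1}),\quad h_3=h_4=E(x_2,x_3^{-1}).
\end{equation}
With $h_0=E(x_3,x_2)$, the second one is
\begin{equation}\label{comm}
e_ie'_j=\begin{cases}
e'_je_i&\textrm{if }(i,j)=(1,2)\textrm{ or }(3,4),\\
e'_je_ih_0&\textrm{if }(i,j)=(1,3)\textrm{ or }(2,4),\\
h_0^{-1}e'_je_i&\textrm{if }(i,j)=(1,4)\textrm{ or }(2,3).
\end{cases}
\end{equation}
Define contractions $Q_1,\dots,Q_4$ and $M$ of $B_1$ by
$$Q_iv=P_1e_iv=P_1e'_iv,\qquad M=\frac14(Q_1+Q_2+Q_3+Q_4).$$
By Lemma \ref{absorb}, we have $P_\emptyset Q_i=P_\emptyset$.

\begin{prp}\label{four}
The operators $Q_i$ commute, and $Q_1Q_2Q_3Q_4=P_\emptyset$ on $B_1$. Consequently, if $v\in B_1$ and $P_\emptyset v=0$, then
$$\|M^lv\|\leq4\,(3/4)^l\,\|v\|\qquad\textrm{for all }l\geq0.$$
\end{prp}

\begin{proof}
Let $v\in B_1$. Since $e'_jv\in B_{13}$, we have
$$P_1e_ie'_jv=P_1e_iP_{12}e'_jv=Q_iQ_jv.$$
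In the same way, $P_1e'_je_iv=Q_jQ_iv$. Now $h_0$ fixes $v$, and $P_1h_0^{-1}=P_1$ on tame vectors. So (\ref{comm}) shows that $Q_iQ_j=Q_jQ_i$.

Next, $h_i$ fixes $v$ and has indices $2$ and $3$. By (\ref{triangle}) and Proposition \ref{indep},
$$e_iQ_iv=P_{12}e_ie'_iv=P_{12}h_ie'_iv=P_1e'_iv=Q_iv.$$
Thus the range of $Q_i$ is fixed by $e_i$, and hence by all its conjugates under $W_{\{1\}^c}$. The vector $w=Q_1Q_2Q_3Q_4v$ lies in the range of every $Q_i$. It is therefore fixed by the signed permutation (\ref{swap}), so that $w\in B_1\cap B_2$. It follows that $w=P_1w=P_\emptyset w=P_\emptyset v$.

Finally, $M^l$ is the mean of $4^l$ products of the $Q_i$. If $P_\emptyset v=0$, the products in which all four operators occur vanish on $v$. There are at most $4\cdot3^l$ other products.
\end{proof}

Recall that a cocycle is a map $b:G\to B$ such that $b(gh)=b(g)+gb(h)$.

\begin{df}
A cocycle $b:G\to B$ is \emph{tame} if it vanishes on $W$ and if $b(G_J)\subset B_J$ for every finite set $J$.
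\end{df}

Note that $b(\sigma g\sigma^{-1})=\sigma b(g)$ for $\sigma\in W$, as soon as $b$ vanishes on $W$. A tame cocycle turns out to be determined by one vector of $B_1$.

\begin{prp}\label{cocycle}
Let $b$ be a tame cocycle, and let $u=\frac14\sum_{i=1}^4P_1b(e_i)$. Then $u\in B_1$ and $P_\emptyset u=0$. If $u=0$, then $b=0$.
\end{prp}

\begin{proof}
By Lemma \ref{absorb}, the map $P_\emptyset\circ b$ is a homomorphism from $G$ to the additive group $B$. It vanishes on $W$, and every Nielsen automorphism is conjugate to its inverse. So $P_\emptyset\circ b=0$. Put $q_i=P_1b(e_i)=P_1b(e'_i)$. Then $q_i\in B_1$ and $P_\emptyset q_i=0$, which gives the first assertion.

We claim that
\begin{equation}\label{sym}
(1-Q_j)q_i=(1-Q_i)q_j\qquad\textrm{for all }i,j.
\end{equation}
We may assume that $i<j$. As in the previous proof,
$$P_1b(e_ie'_j)=q_i+Q_iq_j\qquad\textrm{and}\qquad P_1b(e'_je_i)=q_j+Q_jq_i.$$
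We must show that these two vectors are equal. This is obvious in the first case of (\ref{comm}). In the second case, their difference is $P_1e'_je_ib(h_0)$. Since $b(h_0)\in B_{23}$, two applications of Proposition \ref{indep} give
$$P_1e'_je_ib(h_0)=P_1e'_jP_{13}e_ib(h_0)=P_1e'_jP_3b(h_0)=P_\emptyset b(h_0)=0.$$
In the third case, $b(e_ie'_j)=b(h_0^{-1})+h_0^{-1}b(e'_je_i)$. We have $P_1b(h_0^{-1})=P_\emptyset b(h_0^{-1})=0$, and $P_1h_0^{-1}=P_1$ on tame vectors. This proves (\ref{sym}).

Assume that $u=0$. Averaging (\ref{sym}) over $j$, we get $(1-M)q_i=(1-Q_i)u=0$. Hence $q_i=0$ by Proposition \ref{four}. After conjugation by $W$, this says that $P_ab(e)=0$ whenever $a$ is an index of a Nielsen automorphism $e$.

Now apply $b$ to the relation $e_1e'_1h_1=h_1e'_1$:
$$b(e_1)+e_1b(e'_1)+e_1e'_1b(h_1)=b(h_1)+h_1b(e'_1).$$
Here $b(e_1)\in B_{12}$, $b(e'_1)\in B_{13}$ and $b(h_1)\in B_{23}$. By Proposition \ref{indep}, we have $P_{12}e'_1b(h_1)=P_2b(h_1)$ and $P_{12}h_1b(e'_1)=P_1b(e'_1)$. So, applying $P_{12}$, we obtain
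$$b(e_1)=(1-e_1)\big(P_1b(e'_1)+P_2b(h_1)\big)=0.$$
Since $W$ and $e_1$ generate $G$, the cocycle $b$ is zero.
\end{proof}

\begin{rem}
Non-zero tame cocycles exist. An example, with values in the $\ell^2$-space of the free group, is $b(g)=\sum_y(\delta_{g(y)}-\delta_y)$, where $y$ runs over the letters. The condition $u=0$ will therefore have to come from the groups of finite rank.
\end{rem}

\section{\textsc{Proof of Theorem \ref{main}}}

Let $n\geq4$, and let $\Aut(F_n)$ be represented on a Banach space $X$. Let $\cN$ be the set of the $4n(n-1)$ Nielsen automorphisms of $F_n$. Let $\cN_a$ be the set of the $8(n-1)$ ones which have $a$ as an index, and put $\gamma=1/(8(n-1))$.

Let $Z$ be the space of cocycles $b:\Aut(F_n)\to X$ which vanish on $W_{[n]}$. For $b\in Z$, the number $|b|=\|b(e)\|$ does not depend on $e\in\cN$. If $g$ is a product of signed permutations and of $m$ Nielsen automorphisms, then $\|b(g)\|\leq m|b|$. It follows that $(Z,|\cdot|)$ is a Banach space. Define
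$$\xi_b=\gamma\sum_{e\in\cN}b(e),\qquad(\Delta b)(g)=\xi_b-g\xi_b.$$
The vector $\xi_b$ is fixed by $W_{[n]}$, and $\|\xi_b\|\leq\frac n2|b|$. So $\Delta$ is a bounded operator on $Z$, and its range consists of coboundaries.

For $I\subset[n]$, consider the operator on $X$ given by
$$L_I=\gamma\sum_{e\in\cN\cap G_{I^c}}(1-e).$$
It has the form $\kappa(1-T)$, with $\kappa\geq0$ and $\|T\|\leq1$. By the triangle inequality,
\begin{equation}\label{accr}
t\|v\|\leq\|(t+L_I)v\|\qquad\textrm{for all }t\geq0\textrm{ and }v\in X.
\end{equation}
Put $u_a=\gamma\sum_{e\in\cN_a}b(e)$, so that $\|u_a\|\leq|b|$. If $e$ commutes with $e_i$, the cocycle relation gives $(1-e_i)b(e)=(1-e)b(e_i)$. Since $\cN_1\cap\cN_2$ has $8$ elements, we deduce that
\begin{equation}\label{split}
\big\|(\Delta b)(e_i)-L_{12}b(e_i)-(1-e_i)(u_1+u_2)\big\|\leq\frac{2|b|}{n-1}\qquad(1\leq i\leq4).
\end{equation}

\begin{prp}\label{gap}
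There exist $n_0\geq4$ and $c>0$, depending only on $r$ and $\tau$, with the following property. For $n\geq n_0$ and every representation of $\Aut(F_n)$ on a space $X\in\cT(r,\tau)$,
$$|tb+\Delta b|\geq c\,|b|\qquad\textrm{for all }b\in Z\textrm{ and }t\geq0.$$
\end{prp}

\begin{proof}
Suppose not. Then there are integers $n_k\to\infty$, representations of $\Aut(F_{n_k})$ on spaces $X_k\in\cT(r,\tau)$, numbers $t_k\geq0$, and cocycles $b_k$ vanishing on $W_{[n_k]}$, such that
$$|b_k|=1\qquad\textrm{and}\qquad|t_kb_k+\Delta b_k|\to0.$$
Let $B$ be the ultraproduct of the $X_k$, as in Proposition \ref{ultra}. The $b_k$ define a cocycle $b:G\to B$, which vanishes on $W$ and satisfies $\|b(e_1)\|=1$. We will show that $b=0$.

We write $v_k\approx w_k$ when $\|v_k-w_k\|$ tends to $0$ along the ultrafilter. We denote by $u_a^k$ the vector $u_a$ attached to $b_k$, and we omit $k$ from the notation for $\gamma$, $\cN_a$ and $L_I$. By (\ref{split}),
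\begin{equation}\label{harm}
(t_k+L_{12})b_k(e_i)\approx(e_i-1)(u_1^k+u_2^k)\qquad(1\leq i\leq4).
\end{equation}

\medskip\noindent\emph{Step 1: the cocycle $b$ is tame.}
By (\ref{split}), the left-hand side of (\ref{harm}) is bounded. By (\ref{accr}), the sequence $(t_k)$ is bounded, and hence so is $(L_{12}b_k(e_1))$. Let $e=E(x_3,x_4)$. The vector $b_k(e_1)$ is fixed by $W_{[n_k]\setminus\{1,2\}}$, and the Nielsen automorphisms which occur in $L_{12}$ are the conjugates of $e$ under this group. Therefore
$$L_{12}b_k(e_1)=\frac{(n_k-2)(n_k-3)}{2(n_k-1)}\Big(b_k(e_1)-P_{12}^k\,e\,b_k(e_1)\Big).$$
The scalar factor tends to infinity. By Proposition \ref{ultra}, we get $P_{12}eb(e_1)=b(e_1)$, and Proposition \ref{inv} shows that $b(e_1)\in B_{12}$. By conjugation, $b(s)\in B_J$ for every Nielsen automorphism $s\in G_J$. As $G_J$ preserves $B_J$, the cocycle relation gives $b(G_J)\subset B_J$.

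\medskip\noindent\emph{Step 2: comparison of $L_1$ and $L_{12}$.}
Let $(w_k)$ be a bounded sequence, with $w_k$ fixed by $W_{[n_k]\setminus\{1,2\}}$, whose class $w$ lies in $B_{12}$. We claim that
\begin{equation}\label{cmp1}
L_1P_1^kw_k\approx P_1^kL_{12}w_k,
\end{equation}
and that
\begin{equation}\label{cmp2}
L_1w_k\approx L_{12}w_k\qquad\textrm{if moreover }w\in B_1.
\end{equation}
Indeed, $\cN_2\setminus\cN_1$ is the union of four orbits under conjugation by $W_{[n_k]\setminus\{1,2\}}$, each of size $2(n_k-2)$. They have representatives $f_1,\dots,f_4$ with indices $2$ and $3$, independent of $k$. Hence
$$(L_1-L_{12})w_k=\frac{n_k-2}{4(n_k-1)}\sum_{i=1}^4P_{12}^k(1-f_i)w_k.$$
If $w\in B_1$, then $(1-f_i)w=0$, and (\ref{cmp2}) follows. In general, by Proposition \ref{ultra}, the class of $(P_1^k(L_1-L_{12})w_k)$ is $\frac14\sum_iP_1(1-f_i)w$. This vector is zero by Lemma \ref{absorb}. Since $L_1$ commutes with $P_1^k$, we obtain (\ref{cmp1}).

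\medskip\noindent\emph{Step 3: two approximate identities.}
Call a bounded sequence $(v_k)$ \emph{admissible} if $v_k$ is fixed by $W_{[n_k]\setminus\{1\}}$ and the class $v$ of $(v_k)$ lies in $B_1$. Let $M_k=\frac14\sum_iP_1^ke_i$, which is a contraction of $X_k$. If $(v_k)$ is admissible, then so is $(M_kv_k)$, and its class is $Mv$ by Proposition \ref{ultra}. Apply (\ref{cmp1}) to $w_k=e_iv_k$, note that $e_i$ commutes with $L_{12}$, and then apply (\ref{cmp2}) to $v_k$. This gives
\begin{equation}\label{LM}
L_1M_kv_k\approx M_kL_{12}v_k\approx M_kL_1v_k.
\end{equation}

We have $u_1^k=\frac14\sum_iP_1^kb_k(e_i)$. So $(u_1^k)$ is admissible, and its class is the vector $u$ of Proposition \ref{cocycle}. By (\ref{cmp1}) applied to $w_k=b_k(e_i)$, and by (\ref{harm}),
$$(t_k+L_1)u_1^k\approx\frac14\sum_{i=1}^4P_1^k(e_i-1)(u_1^k+u_2^k).$$
The class $u'$ of $(u_2^k)$ is the image of $u$ under the transposition of $x_1$ and $x_2$, so it lies in $B_2$. By Proposition \ref{indep}, $P_1e_iu'=P_\emptyset u'=P_1u'$. Thus $P_1^k(e_i-1)u_2^k\approx0$, and we are left with
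\begin{equation}\label{eig}
(1+t_k+L_1)u_1^k\approx M_ku_1^k.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
From (\ref{LM}) and (\ref{eig}) we get, by induction on $l\geq0$,
$$(1+t_k+L_1)M_k^lu_1^k\approx M_k^{l+1}u_1^k.$$
By (\ref{accr}), this implies $\|M^lu\|\leq\|M^{l+1}u\|$ for all $l$. On the other hand, $P_\emptyset u=0$, so $M^lu$ tends to $0$ by Proposition \ref{four}. Hence $u=0$. By Proposition \ref{cocycle}, the cocycle $b$ is zero, which contradicts $\|b(e_1)\|=1$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $n\geq n_0$, and let $\Aut(F_n)$ act by affine isometries on $B\in\cT(r,\tau)$. Form $Z$ and $\Delta$ from the linear part of the action. The operator $t+\Delta$ is invertible for $t>\|\Delta\|$. If it is invertible for some $t\geq0$, then its inverse has norm at most $1/c$ by Proposition \ref{gap}, so $t'+\Delta$ is invertible whenever $|t'-t|<c$. After finitely many steps, we find that $\Delta$ is invertible and that $\|\Delta^{-1}\|\leq1/c$.

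Let $v\in B$ and $D=\max_{s\in\Sigma_n}\|s\cdot v-v\|$. Let $o$ be the mean of the points $\sigma\cdot v$, for $\sigma\in W_{[n]}$. It is fixed by $W_{[n]}$. By (\ref{swap}), every element of $W_{[n]}$ has length at most $4n$ with respect to $\Sigma_n$, so $\|o-v\|\leq4nD$. The cocycle $b(g)=g\cdot o-o$ belongs to $Z$, and $|b|\leq D$ because $\cN$ is invariant under conjugation by $W_{[n]}$.

Write $b=\Delta b'$, and let $\xi=\xi_{b'}$. Then $b(g)=\xi-g\xi$ for all $g$, which means that $o+\xi$ is a fixed point. Moreover $\|\xi\|\leq nD/(2c)$. The theorem follows, with $C=4+1/(2c)$.
\end{proof}

\section{\textsc{Property $(F_{L_p(\cM)})$ and other consequences}}

We first pass to subgroups of finite index by the usual induction. The point is that $n_0$ does not depend on the index.

\begin{prp}\label{index}
Let $n_0$ be as in Theorem \ref{main}, and let $n\geq n_0$. Every finite index subgroup of $\Aut(F_n)$ or $\Out(F_n)$ has $(F_B)$ for all $B\in\cT(r,\tau)$.
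\end{prp}

\begin{proof}
Property $(F_B)$ passes to quotients, so it suffices to consider a finite index subgroup $\Lambda$ of $\Gamma=\Aut(F_n)$. Let $\Lambda$ act on $B$ by affine isometries. The maps $f:\Gamma\to B$ such that $f(g\lambda)=\lambda^{-1}\cdot f(g)$, for $g\in\Gamma$ and $\lambda\in\Lambda$, form an affine space. A choice of coset representatives identifies it with $\ell^r(\Gamma/\Lambda;B)$, which belongs to $\cT(r,\tau)$. The group $\Gamma$ acts on it by left translations, and these are affine isometries. A fixed point is a constant map, and its value is fixed by $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{char}]
If $B\in\cT(r,\tau)$, then every space finitely representable in $B$ belongs to $\cT(r,\tau)$. So (i) implies (ii) by Proposition \ref{index}. Clearly (ii) implies (iii).

Assume that (i) fails, and let $\Gamma=\Aut(F_n)$ with $n\geq2$. Then $\ell^1(\Gamma)$ is finitely representable in $B$, and so is its subspace $B'$ of functions with sum $0$. The functions with sum $1$ form an affine space over $B'$, on which $\Gamma$ acts isometrically by left translations. As $\Gamma$ is infinite, there is no fixed point. So (iii) fails.
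\end{proof}

\begin{proof}[Proof of Theorem \ref{nc}]
The space $L_p(\cM)$ has type $\min(p,2)$, with a constant which depends only on $p$ (see \cite[Section 5]{PX}). So Proposition \ref{index} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{acyl}]
The groups $\Out(F_n)$, $n\geq3$, are acylindrically hyperbolic \cite{BF,Os}. By \cite[Theorem 1.1]{MO}, any countable family of countable acylindrically hyperbolic groups has a common quotient which is finitely generated and acylindrically hyperbolic. By Theorem \ref{main}, a common quotient of the groups $\Out(F_n)$ has $(F_B)$ for every $B$ of nontrivial type.
\end{proof}

\begin{rem}
Suppose that a group acts on $B\in\cT(r,\tau)$ by affine maps which are all $\lambda$-Lipschitz. The action is isometric for the norm $\sup_g\|gv\|$, and with this norm $B$ belongs to $\cT(r,\lambda\tau)$. So the results above hold for such actions too, with $n_0$ depending also on $\lambda$.
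\end{rem}

The case of the Schatten class $\mathcal{S}_p$ gives a rigidity statement of the kind proved by Puschnigg \cite{Pu} for higher rank lattices.

\begin{cor}
Let $1<p<\infty$ and $n\geq n(p)$, and let $\Lambda$ have finite index in $\Aut(F_n)$. Let $\pi$ and $\pi'$ be unitary representations of $\Lambda$ on the same Hilbert space, such that $\pi(g)-\pi'(g)\in\mathcal{S}_p$ for all $g\in\Lambda$. Then $\pi$ and $\pi'$ are unitarily equivalent up to finite-dimensional summands.
\end{cor}

\begin{proof}
The formula $g\cdot T=\pi(g)T\pi'(g)^{-1}$ defines an isometric action on the affine space $1+\mathcal{S}_p$. By Theorem \ref{nc}, it has a fixed point $T$, which is a Fredholm operator intertwining $\pi'$ and $\pi$. The partial isometry in the polar decomposition of $T$ gives the required equivalence.
\end{proof}

Lubotzky and Pak \cite{LP} observed that property $(T)$ for $\Aut(F_n)$ makes the components of the product replacement graphs into expanders. The vertices of these graphs are the generating $n$-tuples of a finite group, and we take the edges to be given by $\Sigma_n$. The following inequality applies in particular to their components.

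\begin{cor}
Let $n_0$ and $C$ be as in Theorem \ref{main}, let $n\geq n_0$, and let $B\in\cT(r,\tau)$. For every transitive action of $\Aut(F_n)$ on a finite set $\Omega$ and every map $f:\Omega\to B$,
$$\frac1{|\Omega|^2}\sum_{\omega,\omega'\in\Omega}\|f(\omega)-f(\omega')\|^r\leq(2Cn)^r\max_{s\in\Sigma_n}\frac1{|\Omega|}\sum_{\omega\in\Omega}\|f(s\omega)-f(\omega)\|^r.$$
In particular, a sequence of finite connected Schreier graphs of $\Aut(F_n)$ whose sizes tend to infinity does not embed coarsely into $B$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the representation on $\ell^r(\Omega;B)$, whose fixed vectors are the constant maps. The inequality then follows from the triangle inequality. It shows that a $1$-Lipschitz map sends at least half of the pairs of vertices to pairs of points at bounded distance, the bound being independent of $\Omega$. But the degree of the graphs is bounded, so most pairs of vertices are far apart when $|\Omega|$ is large.
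\end{proof}

\end{document}
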